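\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Sn}{\mathbb S^n}
\newcommand{\ep}{\varepsilon}
\newcommand{\ph}{\varphi}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\TT}{^{\rm TT}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}

\title{Equality and strict inequality in the spinorial Yamabe problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
On a compact spin manifold of dimension $n$, the conformal infimum $\lmin^+$ of the first positive Dirac eigenvalue, at unit volume, is at most its value on the round sphere. It has been an open problem whether equality characterizes the sphere. We show that it does not, in any dimension. Equality holds, and the infimum is not attained, on long products $\mathbb S^1\times\mathbb S^{n-1}$ with a suitable spin structure ($n\ge2$), and for explicit non conformally flat metrics on $\Sn$ ($n\geq3$). For $n\ge6$ this happens on an open set of metrics. We also give a condition on the Weyl tensor which implies strict inequality for $n\ge6$.

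\medskip\noindent\textbf{R\'esum\'e.} En toute dimension $n\ge2$, l'invariant $\lmin^+$ peut prendre sa valeur sph\'erique, sans \^etre atteint, sur une vari\'et\'e non conforme \`a la sph\`ere. Pour $n\geq6$, cela se produit sur un ouvert de m\'etriques, tandis qu'une condition sur le tenseur de Weyl entra\^ine l'in\'egalit\'e stricte.
\end{abstract}

\section{Introduction}

Consider a compact connected spin manifold $(M,g,\sigma)$ of dimension $n\ge2$. Write $\lambda_1^+(g)$ and $\lambda_1^-(g)$ for the positive and negative eigenvalues of the Dirac operator $D$ closest to $0$, and put
$$\lmin^\pm(M,[g],\sigma)=\inf_{\tilde g\in[g]}|\lambda_1^\pm(\tilde g)|\Vol(M,\tilde g)^{1/n}.$$
These numbers are positive \cite{Lott,A03}. By \cite{A03,AHM04,AGHM} they satisfy
\begin{equation}\label{large}
\lmin^\pm(M,[g],\sigma)\le\Lambda:=\lmin^+(\Sn)=\tfrac n2\,\omega_n^{1/n},\qquad\omega_n=\Vol(\Sn).
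\end{equation}
When the inequality is strict, Ammann \cite{A09} solves the equation
\begin{equation}\label{yam}
D\psi=\lambda|\psi|^{\frac2{n-1}}\psi,\qquad\|\psi\|_{\frac{2n}{n-1}}=1,
\end{equation}
with $\lambda=\pm\lmin^\pm$. Through Hijazi's inequality \cite{Hij}, strictness also gives the inequality by which Aubin and Schoen solved the Yamabe problem. Their theorems suggest two questions. Is \eqref{large} strict unless $M$ is conformal to $\Sn$? Is it at least strict when $n\ge6$ and $g$ is not conformally flat?

Ammann, Humbert and Morel \cite{AHM04,AHM06} proved strictness when $g$ is conformally flat, $D$ is invertible, and the mass endomorphism has an eigenvalue of the appropriate sign. For $n\geq3$, this endomorphism is generically nonzero among metrics with invertible $D$ that are flat near the given point \cite{ADHH}. Isobe and Xu \cite{IX} found non conformally flat examples of strictness on $\Sn$, $n\ge4$. A positive answer to the second question was announced in \cite{SX}. Wei and Xu \cite{WX} recently pointed out a gap in that proof, and they record the first question as open. For certain tori, a negative answer is conjectured in \cite{KMP}.

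We answer both questions negatively, and we give a criterion for strictness which needs neither conformal flatness nor invertibility of $D$. Three notations are used in the statement.
\begin{itemize}
\item For the Weyl tensor $W$, set $W_{rs}=\sum_{i,j}W_{ijrs}\,e_i\cdot e_j$ and $|W|^2=\sum W_{ijrs}^2$ in an orthonormal frame.
\item Let $M_L=(\R/L\mathbb Z)\times\mathbb S^{n-1}$ with the product metric. Give $\R\times\mathbb S^{n-1}\simeq\R^n\setminus\{0\}$ the spin structure induced by $\R^n$. The periodic and antiperiodic spinors on it define spin structures $\sigma_+$ and $\sigma_-$ on $M_L$.
\item On the round sphere $(\Sn,g_0)\subset\R^{n+1}$, $n\ge3$, let $h=dH\otimes dH$, where $H=x_1^2+x_2^2-x_3^2-x_4^2$.
\end{itemize}

\begin{theorem}\label{main}
\begin{enumerate}
\item[(1)] Let $n\ge6$. Assume that at some point of $M$ a unit spinor $\Psi$ satisfies
$$\sum_{r,s}|W_{rs}\cdot\Psi|^2<\tfrac43|W|^2.$$
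Then $\lmin^\pm(M,[g],\sigma)<\Lambda$.
\item[(2)] Let $n\ge2$ and let $L$ be large. For both spin structures $\sigma_\pm$ on the conformally flat manifold $M_L$, $D$ is invertible and the mass endomorphism vanishes everywhere. For $\sigma_+$ one has $\lmin^\pm<\Lambda$. For $\sigma_-$ one has $\lmin^+=\lmin^-=\Lambda$.
\item[(3)] Let $n\ge3$. For all small $t\ne0$, the metric $g_0+th$ on $\Sn$ is not conformally flat and satisfies $\lmin^+=\lmin^-=\Lambda$. If $n\ge6$, the same holds for $g_0+th'$, for all small $t\neq0$ and all $h'$ in a fixed $C^\infty$-neighbourhood of $h$.
\end{enumerate}
In all these cases of equality, the infima are not attained, and \eqref{yam} has no $C^1$ solution with $0<|\lambda|\le\Lambda$.
\end{theorem}

\begin{remark}
By (2), the hypothesis on the mass in \cite{AHM04} cannot be dropped, in any dimension. By (3), for $n\ge6$ strict inequality is not even a dense condition, so Theorem 1.1 and Corollary 1.2 of \cite{SX} are false. Part (1) applies, for instance, to every non-flat manifold of dimension $n\geq 6$ with a nonzero parallel spinor. We do not determine the optimal range of $L$ in (2), and we do not claim openness for $n\le5$.
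\end{remark}

\begin{remark}
The closest earlier work is \cite{WX}. Wei and Xu observed that the energy of a bubble contains a positive scalar term and a Clifford $4$-form, both quadratic in $W$. For special metrics on $\Sn$, $n\ge20$, they obtained solutions on either side of the spherical energy. Part (1) is this competition on an arbitrary manifold. The cases of equality require more, since \emph{all} solutions of low energy must be excluded. The case of $\sigma_+$ is included for contrast. It is known for $n=2$ \cite{A09}, and it is related to the Delaunay-type solutions of \cite{MSX}.
\end{remark}

\section{Principle and proof of Theorem \ref{main}}

Strict inequality is obtained from a test spinor. For equality we argue by contradiction. A solution of low energy must be close to a Killing spinor of a round metric, and an expansion, uniform in the concentration of that spinor, shows that its energy is too large.

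Put $m=\frac{n-1}2$, $p=\frac{2n}{n+1}$ and $q=\frac{2n}{n-1}$. We write $\la\cdot,\cdot\ra$ for the \emph{real part} of the Hermitian product and $(\cdot,\cdot)$ for its integral. Thus $\la X\cdot\psi,\psi\ra=0$ for every vector $X$. Reversing the sign of Clifford multiplication changes $D$ into $-D$ and affects no argument, so we treat only $\lmin^+$. Set
$$F(\psi)=\tfrac n2|\psi|^{q-2}\psi,\qquad E(\psi)=\int|\psi|^q,\qquad J(\psi)=\frac{\|D\psi\|_p^2}{(D\psi,\psi)}.$$
When $g$ is replaced by $u^2g$, we replace $\psi$ by $u^{-m}\psi$ and $\ph=D\psi$ by $u^{-m-1}\ph$. This preserves $E$, $J$, $\|\ph\|_p$, $(\ph,\psi)$ and the equation $D\psi=F(\psi)$. On $\Sn$ we write $G_0=D^{-1}$, and a \emph{Killing spinor} is a solution of $\nabla_X\psi=-\frac12X\cdot\psi$. Killing spinors have constant length and form the $\frac n2$-eigenspace of $D$.

\begin{proposition}\label{known}
\begin{enumerate}
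\item[(a)] {\rm\cite{A03}} $\lmin^+$ is the infimum of $J(\psi)$ over the spinors with $(D\psi,\psi)>0$.
\item[(b)] {\rm\cite{A09}} If $\lmin^+<\Lambda$, then \eqref{yam} has a $C^1$ solution with $\lambda=\lmin^+$.
\item[(c)] {\rm\cite{Hij,Bar}} On $\Sn$, $(G_0\ph,\ph)\le\Lambda^{-1}\|\ph\|_p^2$. Hence nonzero solutions of $D\psi=F(\psi)$ have $E\ge\omega_n$.
\item[(d)] {\rm\cite{BMW}} The $H^{1/2}$ solutions on $\Sn$ with $E=\omega_n$ are the images of unit Killing spinors under conformal diffeomorphisms.
\end{enumerate}
\end{proposition}

Call $\psi$ a \emph{small solution} if it is $C^1$, $D\psi=F(\psi)$ and $0<E(\psi)\le\omega_n$. A solution of \eqref{yam} with $\lambda>0$ rescales to a solution of $D\psi=F(\psi)$ with $E=(2\lambda/n)^n$, which is small exactly when $\lambda\leq\Lambda$. If a metric attains $\lmin^+$, then (a) and H\"older's inequality force its first eigenspinors to have constant length, so a small solution exists. By (b) and \eqref{large}, \emph{all the assertions on equality follow once small solutions are excluded.}

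\subsection{Two tools}

The first tool is a form of Lions' concentration-compactness principle.

\begin{lemma}\label{cc}
Let $\psi_j$ be spinors on $\Sn$ with $0<c\le E(\psi_j)\le\omega_n$ and $\int x\,|\psi_j|^q=0$, such that $\psi_j-G_0F(\psi_j)\to0$ in $L^q$. Then a subsequence converges in $L^q$ to a unit Killing spinor.
\end{lemma}

\begin{proof}
The operator $G_0:L^p\to L^s$ is bounded for $s=q$ and compact for $s<q$. So we may assume that $\psi_j\to\psi$ almost everywhere, with $\psi=G_0F(\psi)$. Put $r_j=\psi_j-\psi$. By the Brezis--Lieb lemma, $E(\psi_j)=E(\psi)+E(r_j)+o(1)$ and $r_j-G_0F(r_j)\to0$ in $L^q$. Also $G_0F(r_j)\to0$ in $L^p$. For smooth $\chi\ge0$ we have $\chi G_0\ph=G_0(\chi\ph+\nabla\chi\cdot G_0\ph)$, hence
$$\tfrac n2\int\chi^2|r_j|^q=\big(G_0(\chi F(r_j)),\chi F(r_j)\big)+o(1)\le\tfrac n2\,\omega_n^{-1/n}\Big(\int\chi^p|r_j|^q\Big)^{1+1/n}+o(1).$$
Let $\nu$ be a weak limit of the measures $|r_j|^q$. Every closed set has $\nu$-measure $0$ or at least $\omega_n$. If $\nu\neq0$, then $\nu$ is a point mass of weight $\omega_n$ and $\psi=0$, which contradicts $\int x|\psi_j|^q=0$. So the convergence is strong, and (c) and (d) apply to $\psi$. Since $\int x|\psi|^q=0$, the conformal map in (d) is an isometry.
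\end{proof}

The condition on the centre of mass is arranged by Hersch's argument. For $a\in\Sn$ and $0<\ep\le1$, let $\tau_{a,\ep}$ be the dilation $z\mapsto\ep z$ in stereographic coordinates centred at $a$. Let $\nu$ be a probability measure with bounded density. The centre of mass of $\tau_{a,\ep}^*\nu$ is a continuous function of the point $(1-\ep)a$ of the unit ball, with boundary value $-a$. It therefore has a zero.

The second tool compares Dirac operators. Let $g_0$ be a round or flat metric, let $k$ be a trace-free symmetric endomorphism field, and put $b=e^k$. The metric $g^k=g_0(b^{-1}\cdot,b^{-1}\cdot)$ has the same volume form as $g_0$, and every conformal class contains exactly one such metric. Identify the spinor bundles through $b$, as in \cite{BG}. Writing the spin connection in the frame $(be_i)$ gives
\begin{equation}\label{Dk}
D_k=\sum_ie_i\cdot\nabla_{be_i}+\tfrac12\dv b+\Omega_k,\qquad
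\Omega_k=\tfrac14\sum_{i,j,l}\la b^{-1}(\nabla_{be_i}b)e_j,e_l\ra\,e_i\wedge e_j\wedge e_l ,
\end{equation}
where vectors and forms act by Clifford multiplication. As $\nabla_ik$ is symmetric, $\Omega_k$ has no term linear in $k$. Its quadratic term is
\begin{equation}\label{Om2}
\Omega^{(2)}_k=-\tfrac14\sum k_{ls}\nabla_ik_{sj}\;e_i\wedge e_j\wedge e_l .
\end{equation}
We write $P=D_k-D_0$; this operator is formally self-adjoint. For a $3$-form $\Omega$ and a vector $x$ we shall use
\begin{equation}\label{cliff}
(\ep+x)\cdot\Omega\cdot(\ep-x)=\ep^2\Omega-x\cdot\Omega\cdot x+2\ep\,x\wedge\Omega,
\end{equation}
in which $x\cdot\Omega\cdot x$ is again a $3$-form.

\subsection{The strict inequality: proof of (1)}

The hypothesis is conformally invariant. After a conformal change we may assume that $\det g=1$ near the given point, in normal coordinates \cite{Gun}. Then $g=g^k$ with $g_0$ flat, $k(x)x=0$, and $k=k_2+O(|x|^3)$, where $(k_2)_{ij}=\frac16\sum W_{irjs}x_rx_s$. The sign convention for $W$ is immaterial. Note that $\dv k_2=0$. Put
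$$f=\frac{2\ep}{\ep^2+|x|^2},\qquad U=\frac{f^{n/2}}{\sqrt{2\ep}}(\ep-x)\cdot\Psi .$$
Then $|U|^2=f^{n-1}$, $D_0U=F(U)$ and $E(U)=\omega_n$. Since $bx=x$, \eqref{Dk} gives
$$PU=(\tr b-n)\frac{f^{n/2}}{\sqrt{2\ep}}\Psi+(\tfrac12\dv b+\Omega_k)\cdot U=O(|x|^2|U|).$$

Take $\psi=\chi U$, where $\chi$ is a fixed radial cut-off function, and let $\theta=D_k\psi-F(U)$ on $\R^n$. Then $\|\theta\|_p^p=O(\ep^{mp}+\ep^{3p}|\log\ep|)$, which is $o(\ep^4)$ because $n\ge6$. For $1<p\le2$ we have $|A+B|^p\le|A|^p+p|A|^{p-2}\la A,B\ra+C|B|^p$. With $\varrho=\frac2{n\omega_n}\int\chi\la PU,U\ra$ we get
$$\|D_k\psi\|_p^p\le(\tfrac n2)^p\omega_n\big(1+p\varrho+o(\ep^4)\big),\qquad(D_k\psi,\psi)=\tfrac n2\omega_n\big(1+\varrho+O(\ep^{n-1})\big).$$

We now compute $\varrho$. By \eqref{Om2} and the Bianchi identity, $\Omega_k=\Omega_3+O(|x|^4)$, with
$$\Omega_3=\tfrac1{96}\sum W_{lbsc}W_{ijsd}\,x_bx_cx_d\;e_i\wedge e_j\wedge e_l.$$
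This form is odd in $x$, so the first two terms of \eqref{cliff} integrate to zero. Therefore
$$\int\chi\la PU,U\ra=\int_{\R^n} f^n\Big(\tfrac14|k_2|^2+\la(x\wedge\Omega_3)\cdot\Psi,\Psi\ra\Big)+O(\ep^5|\log\ep|).$$
The mean of $x_ax_bx_cx_d$ on the unit sphere is $(\delta_{ab}\delta_{cd}+\delta_{ac}\delta_{bd}+\delta_{ad}\delta_{bc})/(n(n+2))$. Using the Bianchi identity again, the means of $|k_2|^2$ and $x\wedge\Omega_3$ are
$$\frac{|W|^2}{24n(n+2)}\qquad\text{and}\qquad-\frac{\Phi}{64n(n+2)},\qquad\text{where }\Phi=\sum_{r,s}W_{rs}\wedge W_{rs}.$$
In the Clifford algebra $\sum W_{rs}\cdot W_{rs}=\Phi-2|W|^2$, so $\la\Phi\cdot\Psi,\Psi\ra=2|W|^2-\sum|W_{rs}\cdot\Psi|^2$. Finally, $\int f^n|x|^4=\frac{n(n+2)}{(n-2)(n-4)}\omega_n\ep^4$. Altogether,
$$J(\psi)\le\Lambda\Big(1+\frac{\sum|W_{rs}\cdot\Psi|^2-\frac43|W|^2}{32\,n(n-2)(n-4)}\,\ep^4+o(\ep^4)\Big).$$
This proves (1).\qed

\subsection{The conformally flat case}

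Give $M_L$ the spin structure $\sigma_\kappa$, $\kappa=\pm1$. Since $D^2=-\partial_t^2+D_{\mathbb S^{n-1}}^2\ge m^2$, $D$ has an inverse $G$. Put $\mu=e^L$. Conformally, spinors on $M_L$ are spinors on $\R^n\setminus\{0\}$ with $\gamma\psi=\kappa\psi$, where $(\gamma\psi)(x)=\mu^m\psi(\mu x)$. The annulus $A=\{\mu^{-1/2}<|x|<\mu^{1/2}\}$ is a fundamental domain.

\subsubsection{The Green function}

In the Euclidean metric, $G_0$ has the kernel $G_0(x,y)=-\omega_{n-1}^{-1}(x-y)/|x-y|^n$. Let $\ph$ be bounded and supported in $A$, and let $V=G_0\ph$. Then $V$ is bounded and is $O(|x|^{1-n})$ at infinity, and
\begin{equation}\label{images}
G\ph=\sum_{j\in\mathbb Z}\kappa^j\gamma^jV .
\end{equation}
The mass endomorphism at $x$ is the regular part of the kernel of $G$ on the diagonal. It is thus proportional to $\sum_{j\ne0}\kappa^j\mu^{jm}G_0(\mu^jx,x)$. The terms $j$ and $-j$ cancel, so the mass vanishes.

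\subsubsection{The term beyond the mass}

The conformal round metrics of curvature $1$ on $\R^n\cup\{\infty\}$ are $g_u=u^2g_{\rm eucl}$, with $u=2\ep/(\ep^2+|x-a|^2)$. We call $g_u$ \emph{centred} if $\ep^2+|a|^2=1$. Its chordal distance is $d_u(x,y)=\sqrt{u(x)u(y)}\,|x-y|$. Let $\Pi$ be the $g_u$-parallel transport from $x$ to $y$ along a minimizing geodesic. Let $e$ be the unit tangent of this geodesic at $y$, pointing towards $x$. Stereographic projection with origin $y$ shows that, in the metric $g_u$,
\begin{equation}\label{sphG}
G_0(y,x)=\omega_{n-1}^{-1}d_u(x,y)^{1-n}\,e\cdot\Pi,\qquad\la\psi_0(y),e\cdot\Pi\psi_0(x)\ra=\tfrac12d_u(x,y)
\end{equation}
for every unit Killing spinor $\psi_0$.

\begin{proposition}\label{beyond}
Let $L\to\infty$. For each $L$, let $g_u$ be a centred metric with a unit Killing spinor $\psi_0$, and let $\ph$ be bounded and supported in $A$. Put $Z=G_0\ph-\psi_0$. Assume that, in the metric $g_u$,
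\begin{equation}\label{hyp}
\|Z\|_\infty\to0,\qquad|\Pi Z(x)-Z(y)|=o(\ep)\quad\text{uniformly for }|y|\le\mu^{-1/2},\ |x|\ge\mu^{1/2}.
\end{equation}
Then $(G\ph,\ph)=(G_0\ph,\ph)+(\kappa+o(1))\,\omega_{n-1}(2\ep)^n\mu^{-m}$.
\end{proposition}

\begin{proof}
By \eqref{images} and the symmetry of $G_0$,
$$(G\ph,\ph)=(G_0\ph,\ph)+2\sum_{j\ge1}\kappa^jT_j,\qquad T_j=(\gamma^{-j}V,\ph).$$
The ball $|x|<\mu^{j/2}$ contains $A$, and $\gamma^{-j}V$ is harmonic in it. Put $y=\mu^{-j}x$ and $\nu=x/|x|$. Green's formula gives, in the Euclidean metric,
$$T_j=\mu^{-jm}\int_{|x|=\mu^{j/2}}\la V(y),\nu\cdot V(x)\ra .$$
Here $\nu=\omega_{n-1}|x-y|^{n-1}G_0(y,x)$. By conformal covariance and \eqref{sphG}, the integrand equals $(u(x)u(y))^m\la V(y),e\cdot\Pi V(x)\ra_{g_u}$. Uniformly in $j$ we have $u(y)\sim2\ep$, $u(x)\sim2\ep|x|^{-2}$ and $d_u(x,y)\sim2\ep$. Since $e$ is skew, \eqref{hyp} and \eqref{sphG} give
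$$\la V(y),e\cdot\Pi V(x)\ra_{g_u}=\la V(y),e\cdot(\Pi V(x)-V(y))\ra_{g_u}=\tfrac12d_u(x,y)+o(\ep)=\ep+o(\ep).$$
Hence $T_j=(\frac12+o(1))\,\omega_{n-1}(2\ep)^n\mu^{-jm}$, uniformly in $j$.
\end{proof}

\subsection{Proof of Theorem \ref{main} in the conformally flat case}

Suppose first that $\kappa=1$. Take $\ep=1$, $a=0$ and $\ph=\frac n2\mathbf 1_A\psi_0$. The complement $A^c$ has $g_u$-volume $O(\mu^{-n/2})$. So \eqref{hyp} holds, and $(G_0\ph,\ph)=\frac n2\omega_n+O(\mu^{-n/2})$. As $m<n/2$, Proposition \ref{beyond} gives $(G\ph,\ph)>\frac n2\omega_n\geq\Lambda^{-1}\|\ph\|_p^2$ for large $L$. Thus $\lmin^+<\Lambda$.

Now let $\kappa=-1$, and suppose that small solutions $\psi$ exist for a sequence $L\to\infty$. We pass to subsequences freely, and write $\ph=\mathbf 1_AF(\psi)$ and $V=G_0\ph$.

\medskip\noindent\emph{Step 1: the solution is close to a Killing spinor.} After a translation in $t=\log|x|$, the integral of $|\psi|^q$ over the $\sqrt L$-neighbourhood of $\partial A$ in $M_L$ is $O(L^{-1/2})$. In the cylindrical metric, $|G_0(x,y)|\le Ce^{-m|t-t'|}$ when $|t-t'|\ge1$. Split $\ph$ into its part in that neighbourhood and the rest. For the first part use the boundedness of $G_0:L^p\to L^q$, and for distant regions use Young's inequality. This gives
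$$\sum_{j\ne0}\|V\|_{L^q(\mu^jA)}\to0,\qquad\sum_{j\in\mathbb Z}\|V\|_{L^q(\mu^jA)}\le C\|\ph\|_p .$$
By \eqref{images}, the first relation gives $\mathbf 1_A\psi-G_0F(\mathbf 1_A\psi)\to0$ in $L^q$. The second gives $\|\psi\|_q\le C\|\psi\|_q^{q-1}$, so $E(\psi)\ge c>0$. By Hersch's argument and Lemma \ref{cc}, there are round metrics $g_u$ and unit Killing spinors $\psi_0$ with $\|\mathbf 1_A\psi-\psi_0\|_q\to0$.

Translate again so that $g_u$ is centred. This moves the annulus just used to an annulus $A'$. Both $A^c$ and $A'^c$ have $g_u$-volume $o(1)$, so $\int_{A\cap A'}|\psi|^q\to\omega_n$. Since $\int_A|\psi|^q\le\omega_n$, we still have $\|\mathbf 1_A\psi-\psi_0\|_q\to0$ after this translation. From now on all norms refer to $g_u$, and $\ph_0=F(\psi_0)$.

\medskip\noindent\emph{Step 2: uniform convergence.} Let $r=\ep\mu^{-1/2}$ and $\rho(x)=d_u(x,\{0,\infty\})$. We have $d_u(x,0)^2=2\ep u(x)|x|^2$ and $d_u(x,\infty)^2=2\ep u(x)$. It follows that $\rho\ge cr$ on $A$ and $\rho\le Cr$ on $A^c$. For $x\in A$ and $j\ne0$, it also follows that
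$$\frac{\mu^ju(\mu^jx)}{u(x)}\le\frac{C\ep^2\mu^{-|j|}}{\rho(x)^2}.$$
The $m$-th power of the left side is the factor relating $|\gamma^jV|(x)$ to $|V|(\mu^jx)$. So \eqref{images} gives
\begin{equation}\label{tail}
|\psi-V|\le C\|V\|_\infty(r/\rho)^{n-1}\le C\|V\|_\infty\quad\text{on }A.
\end{equation}
Splitting the kernel of $G_0$ at distance $s$ gives $\|G_0\theta\|_\infty\le C(s\|\theta\|_\infty+s^{-m}\|\theta\|_p)$ for every $\theta$ and every $s>0$. Optimize in $s$ and take $\theta=\ph-\ph_0$. Since $\frac{n-1}{n+1}=\frac1{q-1}$, \eqref{tail} yields
$$\|V-\psi_0\|_\infty\le C\|\ph-\ph_0\|_p^{\frac2{n+1}}\|\ph-\ph_0\|_\infty^{\frac{n-1}{n+1}}\le o(1)\,(1+\|V\|_\infty).$$
Hence $Z=V-\psi_0\to0$ uniformly, and $\ph$ is uniformly bounded.

\medskip\noindent\emph{Step 3: verification of \eqref{hyp}.} Now $\ph-\ph_0\to0$ in $L^{2n}$, so $Z\to0$ in $W^{1,2n}\subset C^{0,1/2}$. Write
$$Z=G_0(F(V)-\ph_0)+G_0(\ph-F(V)).$$
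The first term tends to $0$ in $C^1$, by the Schauder estimates. By \eqref{tail}, $|\ph-F(V)|\le C\min(1,r/\rho)$ on the whole sphere, and this function has $L^{2n}$ norm $O(r^{1/2})$. So the second term is $O(r^{1/2})$ in $C^{0,1/2}$. The points in \eqref{hyp} are at distance $O(\ep)$, hence
$$|\Pi Z(x)-Z(y)|\le o(\ep)+Cr^{1/2}\ep^{1/2}=o(\ep).$$

Propositions \ref{beyond} and \ref{known}(c) now give
$$\tfrac n2E(\psi)=(G\ph,\ph)<(G_0\ph,\ph)\le\tfrac n2\,\omega_n^{-1/n}E(\psi)^{1+1/n}.$$
Thus $E(\psi)>\omega_n$, a contradiction. This proves (2).\qed

\subsection{The non conformally flat case}

Let $n\ge3$ and let $g_0$ be the round metric. Write $P=P_1+P_2+P_3$, where $P_1$ and $P_2$ are the terms linear and quadratic in $k$. For bounded $k$, \eqref{Dk} gives
\begin{equation}\label{Pi}
|P_i\alpha|\le C|k|^{i-1}\big(|k||\nabla\alpha|+|\nabla k||\alpha|\big),\qquad i=1,2,3.
\end{equation}
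Suppose that $N(k)=\|k\|_\infty+\|\nabla k\|_n$ is small. By the H\"older and Sobolev inequalities, $P$ has norm $O(N(k))$ as a map $W^{1,p}\to L^p$ and $H^1\to L^2$. By duality and interpolation, the same holds for $L^2\to H^{-1}$ and $H^{1/2}\to H^{-1/2}$. So $G_k=D_k^{-1}=\sum_{j\geq0}G_0(-PG_0)^j$ exists, and $G_k-G_0=O(N(k))$ between the same spaces, in the reverse direction.

\subsubsection{The second variation}

Fix a unit Killing spinor $\psi_0$. By \eqref{Dk},
\begin{equation}\label{Ppsi}
P\psi_0=\big(\tfrac12(\tr b-n)+\tfrac12\dv b+\Omega_k\big)\cdot\psi_0 .
\end{equation}
The derivative of $F$ at $\psi_0$ is $F'\eta=\frac n2\eta+\frac n{n-1}\la\eta,\psi_0\ra\psi_0$. Put $\mathcal L=D_0-F'$. Let $\ell(\eta)$ consist of $\int x\la\eta,\psi_0\ra$ and of the projection of $\eta$ onto the Killing spinors orthogonal to $\psi_0$. The next lemma is Isobe's nondegeneracy theorem \cite{Iso}; we include a short proof.

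\begin{lemma}\label{nondeg}
$\|\eta\|_{H^{1/2}}\le C\big(\|\mathcal L\eta\|_{H^{-1/2}}+|\ell(\eta)|\big)$, uniformly in $\psi_0$.
\end{lemma}

\begin{proof}
By ellipticity and compactness, it suffices to show that $\mathcal L\eta=0$ and $\ell(\eta)=0$ imply $\eta=0$. For any function $f$, with $\Delta\geq0$,
$$(D_0-\tfrac n2)\big((n-1)f\psi_0+\nabla f\cdot\psi_0\big)=(\Delta f)\psi_0 .$$
Pairing with $\eta$ shows that $s=\la\eta,\psi_0\ra$ satisfies $\Delta s=ns$. So $s$ is linear, and $\ell(\eta)=0$ gives $s=0$. Then $\eta$ is a Killing spinor orthogonal to $\psi_0$, so $\eta=0$.
\end{proof}

The point $(0,\psi_0)$ is critical, in both variables, for $I(k,\psi)=\frac12(D_k\psi,\psi)-\frac n{2q}E(\psi)$. The Hessian there is
$$\mathcal Q(k,\eta)=(P_2\psi_0,\psi_0)+2(P_1\psi_0,\eta)+(\mathcal L\eta,\eta).$$
For a vector field $X$, let $\mathcal KX$ be the trace-free symmetric part of the endomorphism $\nabla X$. It depends only on the conformal class. Every $k$ has an $L^2$-orthogonal decomposition $k=k\TT+\mathcal KX$ with $\dv k\TT=0$.

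\begin{lemma}\label{hess}
The function $\eta\mapsto\mathcal Q(k,\eta)$ has a critical point, and its critical value is
$$Q(k)=\tfrac14\|k\TT\|_2^2+\big(\Omega^{(2)}_{k\TT}\cdot\psi_0,\psi_0\big).$$
\end{lemma}

\begin{proof}
The flow of $X$ acts on pairs $(k,\psi)$ by pull-back, followed by the conformal change which restores the volume form. This action preserves $I$. So the orbit of $(0,\psi_0)$ consists of critical points, and its tangent vector $(-\mathcal KX,\eta_X)$ lies in the kernel of $\mathcal Q$. Thus $\mathcal Q(k,\eta)=\mathcal Q(k\TT,\eta+\eta_X)$, and we may assume that $k=k\TT$. Then $P_1\psi_0=\frac12\dv k\cdot\psi_0=0$, so $\eta=0$ is critical. The value follows from \eqref{Ppsi}.
\end{proof}

\subsubsection{Reflections}

Fix $a\in\Sn$ and let $\rho$ be the distance to $-a$. In stereographic coordinates $y$ centred at $-a$, we have $\psi_0=f_0\,(1-y)\cdot\Psi$, with $f_0=(1+|y|^2)^{-1/2}$ and $\Psi$ constant. Write $\psi_0=\alpha+\alpha'$ with $\alpha=f_0\Psi$. The spinors $f_0(1\pm y)\cdot\Psi$ are smooth on $\Sn$, so $\alpha$ and $\alpha'$ have bounded derivatives. Moreover $|\alpha'|\le\rho$. Define the symmetric form
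$$B_k(\beta,\beta')=(P\beta,\beta')-(G_kP\beta,P\beta').$$
Call $k$ \emph{reflective} if it is invariant under the reflections in $n-2$ mutually orthogonal linear hyperplanes through $a$. The tensor $k\TT$ is then reflective too.

\begin{lemma}\label{refl}
If $k$ is reflective, then $Q(k)=\frac14\|k\TT\|_2^2$. If moreover $N(k)$ is small, then $B_k(\alpha,\alpha)=0$.
\end{lemma}

\begin{proof}
We may take the reflections to be $y_i\mapsto-y_i$, $3\le i\le n$. They act as automorphisms of the real Clifford algebra ${\rm Cl}_n$, and the invariant elements are spanned by $1,e_1,e_2,e_1e_2$.

Let $\Omega=\Omega^{(2)}_{k\TT}$. Then $(\Omega\cdot\psi_0,\psi_0)=\la\mathcal M\Psi,\Psi\ra$, with $\mathcal M=\int f_0^2(1+y)\cdot\Omega\cdot(1-y)$. This element is invariant, and by \eqref{cliff} it lies in $\Lambda^3\oplus\Lambda^4$. So it vanishes.

In the chart $y$, the coefficients of $D_0$ and $D_k$, and the kernel of $G_0$, are odd elements of ${\rm Cl}_n$. Let these operators act on ${\rm Cl}_n$-valued functions. They reverse parity and commute with the reflections, and so does $G_k$, by its Neumann series. Hence $B_k(\alpha,\alpha)=\la\mathcal M'\Psi,\Psi\ra$, where $\mathcal M'=\int f_0\,(P-PG_kP)f_0$ is odd and invariant. Thus $\mathcal M'$ is a vector, and $\la\mathcal M'\Psi,\Psi\ra=0$.
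\end{proof}

\subsubsection{The tensor $h$}

The tensor $h$ is invariant under $O(2)\times O(2)\times O(n-3)$. For every $a$, this group contains reflections in $n-2$ mutually orthogonal hyperplanes through $a$. Let $h^\circ$ be the trace-free part of $h$, viewed as an endomorphism. For $0<\ep\le1$ put
$$\varsigma=\frac\ep{\ep+\rho},\qquad w=\int_{\Sn}\varsigma^4\asymp\begin{cases}\ep^3&n=3,\\ \ep^4\log(2/\ep)&n=4,\\ \ep^4&n\ge5.\end{cases}$$

\begin{lemma}\label{lower}
There is $c>0$ such that $\|(\tau_{a,\ep}^*h^\circ)\TT\|_2^2\ge cw$ for all $a$ and $\ep$.
\end{lemma}

\begin{proof}
The left side equals $\inf_X\int|h^\circ-\mathcal KX|^2u^n$, where $u=|d\tau_{a,\ep}^{-1}|\ge c\,\ep/(\ep+d(a,\cdot))^2$.

Let $n=3$. As $u\ge c\ep$, it suffices to show that $h^\circ$ is not of the form $\mathcal KX$. Write $g_0=ds^2+\cos^2\!s\,d\theta_1^2+\sin^2\!s\,d\theta_2^2$, so that $h=4\sin^2(2s)\,ds^2$. If $h^\circ=\mathcal KX$, averaging allows us to take $X=\chi(s)\partial_s$. The two angular eigenvalues of $\nabla X$, namely $-\chi\tan s$ and $\chi\cot s$, must then be equal. So $X=0$, which is absurd.

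Let $n\ge4$, and let $W'$ be the linearization of the Weyl tensor at $g_0$. It is a second order operator which annihilates $\mathcal KX$ and multiples of $g_0$. We claim that $W'h$ vanishes nowhere. For $t>0$, the metric $g_0+th$ is induced on the graph of $\sqrt t\,H$ in $\Sn\times\R$. By the Gauss equation, $W'h$ is the Weyl part of the curvature tensor with sectional curvatures $K_{ij}=\kappa_i\kappa_j$ in an eigenbasis of $\nabla^2H$, where $\kappa_1\ge\dots\ge\kappa_n$ are the eigenvalues. The combination
$$K_{12}+K_{n-1,n}-K_{1n}-K_{2,n-1}=(\kappa_1-\kappa_{n-1})(\kappa_2-\kappa_n)$$
depends only on this Weyl part. Up to a shift, $\frac12\nabla^2H$ at $x$ is the restriction to $x^\perp$ of the form ${\rm diag}(1,1,-1,-1,0,\dots,0)$. By interlacing, both factors are at least $2$. The claim follows.

Let $B$ be a ball of radius $r\le1$, and let $\chi\geq0$ be a cut-off function supported in $B$ and equal to $1$ on the half ball. Then
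$$cr^n\le\int\chi|W'h|^2=\big(h^\circ-\mathcal KX,\,W'^*(\chi W'h)\big)\le Cr^{n/2-2}\|h^\circ-\mathcal KX\|_{L^2(B)}.$$
So $\int_B|h^\circ-\mathcal KX|^2\ge cr^{n+4}$. For each $i\ge0$ with $r_i=2^i\ep\le1$, choose a ball of radius $r_i/4$ centred at distance $r_i$ from $a$. These balls are disjoint, and their contributions sum to at least $c\sum_i\ep^nr_i^{4-n}\ge cw$.
\end{proof}

\subsection{Proof of Theorem \ref{main} in the non conformally flat case}

Suppose that small solutions exist for a sequence of metrics $g=g_0+th'$, with $t\to0$, $t\ne0$. Here $h'=h$ if $n\le5$, and $h'\to h$ in $C^\infty$ if $n\ge6$. We shall reach a contradiction. This proves all of (3), because a conformally flat metric on $\Sn$ is conformal to a round one by Kuiper's theorem, and so carries a small solution.

The expansion below follows the perturbation scheme of \cite{Iso,IX}. Its error terms must be small compared with $t^2w$, however concentrated the solution is.

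\medskip\noindent\emph{Step 1: choice of coordinates.} For $a\in\Sn$, let $S_a:(T_a\Sn,g_0)\to(T_a\Sn,g)$ be the positive symmetric isometry. On the ball $B(a,1)$ write
$$\exp_a^g\circ S_a\circ(\exp_a^{g_0})^{-1}(x)=\exp_x^{g_0}Y_a(x).$$
Fix a cut-off function $\chi$ equal to $1$ on $[0,\frac12]$ and to $0$ on $[\frac34,\infty)$. Define a diffeomorphism close to the identity by
$$\Theta_{a,\ep}(x)=\exp_x^{g_0}\big(\chi(\ep)\,\chi(d(a,x))\,Y_a(x)\big).$$
It depends continuously on $(1-\ep)a$. Write $[\Theta_{a,\ep}^*g]=[g^{\hat k}]$. Uniformly in $(a,\ep)$,
$$\hat k=t(\hat k_1+o(1))\ \text{ in }C^2,\qquad\hat k_1=-\tfrac12h^\circ+\mathcal KX,$$
where $\hat k_1$ is the derivative of $\hat k$ at $t=0$ for $h'=h$, and is bounded in $C^2$. If $\ep\le\frac12$, then $\hat k$ and $\hat k_1$ vanish at $a$ together with their first derivatives, by the basic property of normal coordinates.

Pull the solution back by $\Theta_{a,\ep}\circ\tau_{a,\ep}$. Hersch's argument applies unchanged, and lets us choose $(a,\ep)$ so that the resulting spinor $\psi$ satisfies
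$$D_k\psi=F(\psi),\qquad\int x|\psi|^q=0,\qquad k=\tau_{a,\ep}^*\hat k .$$
Put $k_1=\tau_{a,\ep}^*\hat k_1$. The construction commutes with the symmetries of $h$ that fix $a$. So $k_1$ is reflective, and so is $k$ when $n\le5$.

The map $\tau=\tau_{a,\ep}$ satisfies $d(a,\tau(\cdot))\le C\varsigma$, $|d\tau|\le C\varsigma/(\ep+\rho)$ and $|\nabla\log|d\tau||\le C/(\ep+\rho)$. Therefore
\begin{equation}\label{weight}
[k_1]\le C,\qquad[k-tk_1]=o(t),\qquad\text{where }[k]=\sup\varsigma^{-2}\big(|k|+(\ep+\rho)|\nabla k|\big).
\end{equation}
Set $\delta=|t|\sqrt w$. Integrating \eqref{weight} gives
\begin{equation}\label{norms}
N(k)\le C|t|,\qquad\|k\|_2+\|\rho\nabla k\|_2\le C\delta,\qquad\|k\|_{W^{1,p}}^q\le C|t|^qw=o(\delta^2).
\end{equation}
For the last bound, $\|k\|_{W^{1,p}}/|t|$ is $O(\ep^m)$ if $n\le4$, $O(\ep^2\log(2/\ep))$ if $n=5$, and $O(\ep^2)$ if $n\ge6$. For $n\ge6$ and any tensor $k'$ we also have
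\begin{equation}\label{six}
\|k'\|_{W^{1,p}}^2+\int\big(|k'|^2+|k'||\nabla k'|\big)\le Cw[k']^2 .
\end{equation}

\medskip\noindent\emph{Step 2: distance to a Killing spinor.} We have $\psi=G_kF(\psi)$. Hence $E(\psi)\ge c>0$ and $\psi-G_0F(\psi)\to0$ in $L^q$, so Lemma \ref{cc} applies. Let $\psi_0$ be the $L^2$-projection of $\psi$ onto the Killing spinors, normalized to unit length. Then $\eta=\psi-\psi_0\to0$ in $L^q$. Put
$$\ph_0=F(\psi_0),\qquad\eta_1=-G_kP\psi_0,\qquad\bar\eta_1=-G_0P_1\psi_0,\qquad\zeta=\eta-\eta_1 .$$
Note that $G_k\ph_0=\psi_0+\eta_1$. Hardy's inequality gives $\|\theta\|_{H^{-1}}\le C\|\rho\,\theta\|_2$ for every $\theta$. With \eqref{Pi} and \eqref{norms}, we obtain
\begin{equation}\label{eta1}
\|\eta_1\|_2\le C\delta,\qquad\|\eta_1-\bar\eta_1\|_2\le C|t|\delta,\qquad\|\eta_1\|_q^q=o(\delta^2).
\end{equation}
Write $F(\psi)=\ph_0+F'\eta+R$. Since $2<q\le3$, we have $|R|\le C|\eta|^{q-1}$. The equation becomes
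\begin{equation}\label{zeta}
\mathcal L\zeta=F'\eta_1+R-P\zeta .
\end{equation}
By \eqref{eta1}, $\|R\|_p=o(\delta)+o(\|\zeta\|_{H^{1/2}})$. The choice of $\psi_0$ and the condition $\int x|\psi|^q=0$ give $\ell(\eta)=O(\|\eta\|_2^2+\|\eta\|_q^q)$. Hence $|\ell(\zeta)|\le C\delta+o(\|\zeta\|_{H^{1/2}})$. As $L^p\subset H^{-1/2}$, Lemma \ref{nondeg} yields
\begin{equation}\label{small}
\|\zeta\|_{H^{1/2}}\le C\delta,\qquad\|\eta\|_q^q=o(\delta^2),\qquad\|R\|_p=o(\delta).
\end{equation}

\medskip\noindent\emph{Step 3: expansion of the energy.} Since $\psi$ is a solution, $E(\psi)=4I(k,\psi)$. Insert $\psi=G_k\ph_0+\zeta$ in the quadratic part of $I$, and expand the other part at $\psi_0$:
$$\tfrac12\big(E(\psi)-\omega_n\big)=-(\ph_0,\eta_1)+(D_k\zeta,\zeta)-(F'\eta,\eta)+O(\|\eta\|_q^q).$$
Here $-(\ph_0,\eta_1)=(G_k\ph_0,P\psi_0)=B_k(\psi_0,\psi_0)$. The Taylor polynomial of order two of $k\mapsto B_k$ is
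$$\bar B_k(\beta,\beta')=((P_1+P_2)\beta,\beta')-(G_0P_1\beta,P_1\beta').$$
We claim that
\begin{equation}\label{BB}
(B_k-\bar B_k)(\psi_0,\psi_0)=O(|t|\delta^2).
\end{equation}
For $n\ge6$ this follows from \eqref{Pi}, \eqref{six} and the bounds on $G_k$ and $G_k-G_0$ from $L^p$ to $L^q$.

For $n\le5$, use $\psi_0=\alpha+\alpha'$. Lemma \ref{refl}, applied to $sk$ for $0\le s\le1$, gives $B_k(\alpha,\alpha)=\bar B_k(\alpha,\alpha)=0$. The remaining terms pair $\alpha'$ with $\beta\in\{\alpha,\alpha'\}$. As $|\alpha'|\le\rho$, \eqref{Pi} and \eqref{norms} give
$$|(P_3\alpha',\beta)|\le C|t|\delta^2,\qquad\|P_i\alpha'\|_2+\|P_i\beta\|_{H^{-1}}\le C|t|^{i-1}\delta .$$
The bounds on $G_k$ and $G_k-G_0$ from $L^2$ to $H^1$ then prove \eqref{BB}.

Put $\bar\eta=\bar\eta_1+\zeta$. Since $D_0\bar\eta_1=-P_1\psi_0$ and $(P_1\psi_0,\psi_0)=0$, we get from \eqref{eta1}, \eqref{small} and \eqref{BB}
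$$\tfrac12\big(E(\psi)-\omega_n\big)=\bar B_k(\psi_0,\psi_0)+(D_0\zeta,\zeta)-(F'\bar\eta,\bar\eta)+o(\delta^2)=\mathcal Q(k,\bar\eta)+o(\delta^2).$$
By \eqref{zeta}, $\mathcal L\bar\eta+P_1\psi_0=\mathcal L\zeta-F'\bar\eta_1$ is $o(\delta)$ in $H^{-1/2}$. Let $\eta_*$ be a critical point of $\mathcal Q(k,\cdot)$. Then
$$|\mathcal Q(k,\bar\eta)-Q(k)|=|(\mathcal L(\bar\eta-\eta_*),\bar\eta-\eta_*)|\le C\|\mathcal L(\bar\eta-\eta_*)\|_{H^{-1/2}}^2=o(\delta^2).$$
Therefore
\begin{equation}\label{final}
E(\psi)=\omega_n+2Q(k)+o(\delta^2).
\end{equation}

\medskip\noindent\emph{Step 4: the sign.} If $n\le5$, then $Q(k)=\frac14\|k\TT\|_2^2$ by Lemma \ref{refl}, and $\|k-tk_1\|_2=o(\delta)$ by \eqref{weight}. If $n\ge6$, then \eqref{six} shows that the quadratic form $Q$ satisfies
$$|Q(k')|\le|(P_2\psi_0,\psi_0)|+C\|P_1\psi_0\|_p^2\le Cw[k']^2,$$
where $P_1,P_2$ are formed with $k'$. By polarization and \eqref{weight}, $Q(k)=t^2Q(k_1)+o(\delta^2)$, and Lemma \ref{refl} applies to $k_1$. In both cases, $k_1\TT=-\frac12(\tau_{a,\ep}^*h^\circ)\TT$, and Lemma \ref{lower} gives
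$$Q(k)=\tfrac14t^2\|k_1\TT\|_2^2+o(\delta^2)\ge c\,\delta^2 .$$
By \eqref{final}, $E(\psi)>\omega_n$ far enough along the sequence. This contradiction completes the proof of Theorem \ref{main}.\qed

\end{document}
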